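\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The diameter of lattice polytopes in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, when $k$ is large in terms of $d$, the largest possible diameter of a lattice polytope contained in the hypercube $[0,k]^d$ is $(\sqrt{2e/\pi}+o(1))\,d\,k^{d/(d+1)}$, where $o(1)$ tends to $0$ as $d$ goes to infinity. This exceeds the largest diameter of a lattice zonotope in the same hypercube by a factor asymptotic to $d/\sqrt{2\pi e}$. Both the construction and the matching upper bound rely on an explicit solution of a Monge--Amp\`ere equation on the hypercube.
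\end{abstract}
\maketitle

\section{Introduction}\label{sec.1}

A lattice polytope is the convex hull of finitely many points of $\Z^d$. Its diameter is the largest distance between two of its vertices in its graph. Owing to its relation with the simplex method, the largest diameter $\delta(d,k)$ of a lattice polytope contained in $[0,k]^d$ has been studied for several decades. Naddef \cite{Naddef} proved that $\delta(d,1)=d$, and Kleinschmidt and Onn \cite{KO} that $\delta(d,k)\leq kd$. The latter bound was refined in \cite{DM} and then in \cite{DP18}, where it is shown that
$$
\delta(d,k)\leq kd-\left\lceil\frac{2d}{3}\right\rceil-(k-3)\quad\text{when }k\geq3.
$$
These bounds are linear in $k$, whereas $\delta(2,k)\sim6(2\pi)^{-2/3}k^{2/3}$ \cite{AZ,Thiele}. A recent account of the subject is given in \cite{Black}.

The known lower bounds come from zonotopes. Let $\delta_z(d,k)$ be the largest diameter of a lattice zonotope contained in $[0,k]^d$. Deza, Manoussakis, and Onn \cite{DMO} conjectured that $\delta(d,k)=\delta_z(d,k)$. Deza, Pournin, and Sukegawa \cite{DPS} proved that, when $d$ is fixed and $k$ goes to infinity,
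\begin{equation}\label{eq.zono}
\delta_z(d,k)\sim c(d)k^\frac{d}{d+1},\quad\text{where}\quad c(d)=\left(\frac{2^d(d+1)^d}{2\,d!\,\zeta(d)}\right)^\frac{1}{d+1}
\end{equation}
and $\zeta$ is Riemann's zeta function. An exact formula for $\delta_z(d,k)$ was later given in \cite{DP22}. We obtain a counterpart of (\ref{eq.zono}) for arbitrary lattice polytopes, with a multiplicative constant that is sharp in high dimension. Throughout the article, the constants implied by $O(\cdot)$ are absolute and those implied by $O_d(\cdot)$ depend only on $d$.

\begin{thm}\label{thm.main}
For every $d\geq3$,
$$
\sqrt{\frac{2e}{\pi}}\,d-O(\log d)\leq\liminf_{k\to\infty}\frac{\delta(d,k)}{k^\frac{d}{d+1}}\leq\limsup_{k\to\infty}\frac{\delta(d,k)}{k^\frac{d}{d+1}}\leq\sqrt{\frac{2e}{\pi}}\,d+O\!\left(d^{5/6}\right).
$$
\end{thm}

By Stirling's formula, $c(d)=2e+O(\log d/d)$. Theorem \ref{thm.main} therefore measures by how much the above conjecture fails in high dimension.

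\begin{cor}\label{cor.main}
As $k$ goes to infinity, the lower and upper limits of the ratio $\delta(d,k)/\delta_z(d,k)$ are both equal to $d/\sqrt{2\pi e}+O(d^{5/6})$.
\end{cor}

Theorem \ref{thm.main} does not give the exact constant in any particular dimension, and we do not quantify how large $k$ needs to be. Since $\delta(d,k)\leq kd$ and $\sqrt{2e/\pi}>1$, the estimate cannot hold before $k$ is exponential in $d$.

Our proofs borrow several ideas. The lower bound glues together zonotopes with short primitive generators, in the spirit of \cite{DMO,DPS}. They are placed along a convex hypersurface, and the diameter is then controlled by the equiaffine metric of that hypersurface. In the plane, this relation between lattice polygons and affine length is due to B\'ar\'any and Prodromou \cite{BP}. The upper bound concatenates random shadow paths, as Dadush and H\"ahnle do in \cite{DH}. Bounding such paths by comparing their total length with the length of their edges is the method of Kelner and Spielman \cite{KS}, which Black and Criado \cite{BC} applied to lattice polytopes to get a bound of $O(dk)$ for a uniformly random shadow. We select the paths by a maximum principle for an operator of the parabolic Monge--Amp\`ere type introduced by Krylov \cite{Krylov}. The two bounds meet because both are built on the function
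$$
f(x)=-\log\cos(\pi x),\qquad -1/2<x<1/2,
$$
which satisfies $f''=\pi^2e^{2f}$. Up to an additive constant, $f(x_1)+\dots+f(x_d)$ is the solution on the hypercube of the equation $\det\nabla^2u=e^{2u}$ of Cheng and Yau \cite{CY}. No result on these equations is used in the proofs.

Section \ref{sec.2} collects a few standard facts. The lower bound is proven in Section \ref{sec.3}. Random shadow paths are studied in Section \ref{sec.4}, and the proof of Theorem \ref{thm.main} is completed in Section \ref{sec.5}.

\section{Normal cones and primitive points}\label{sec.2}

From now on, $d\geq3$. We write $\|\cdot\|$ for the Euclidean norm, and $A\preceq B$ or $A\prec B$ when the matrix $B-A$ is positive semidefinite or positive definite. The volume of the $n$-dimensional unit ball is denoted by $\omega_n$. For $n\geq2$,
\begin{equation}\label{eq.ball}
\omega_{n-1}=(2\pi e/n)^{n/2}e^{O(\log n)}.
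\end{equation}

The support function of a compact convex set $P$ is $h_P(w)=\max_{x\in P}w\cdot x$. If $P$ is a polytope, the normal cone $N(F)$ of a face $F$ is the set of the vectors $w$ such that $w\cdot x=h_P(w)$ for all $x$ in $F$ (see \cite{Ziegler}). The \emph{vector} $u_E$ of an edge $E$ is the difference of its vertices, taken in either order. The cone $N(E)$ is the intersection of the normal cones of these two vertices, and it spans the hyperplane $u_E^\perp$. The gradient of $h_P$ is constant inside the normal cone of each vertex, and jumps by $\pm u_E$ across $N(E)$. Hence, in the sense of distributions,
\begin{equation}\label{eq.hess}
\nabla^2h_P=\sum_E\frac{u_Eu_E^T}{\|u_E\|}\,\sigma_E,
\end{equation}
where $\sigma_E$ is the $(d-1)$-dimensional Lebesgue measure on $N(E)$.

Let $\PP^d$ be the set of the primitive points of $\Z^d$, those whose coordinates have greatest common divisor $1$. We need the following classical estimates.

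\begin{lem}\label{lem.count}
If $R\geq1$ and $K$ is a convex subset of the ball of radius $R$ centered at the origin of $\R^d$, then
$$
|K\cap\Z^d|=\vol(K)+O_d(R^{d-1})\quad\text{and}\quad|K\cap\PP^d|=\frac{\vol(K)}{\zeta(d)}+O_d(R^{d-1}).
$$
\end{lem}
\begin{proof}
The points within distance $\sqrt{d}$ of the boundary of $K$ form a set of volume $O_d(R^{d-1})$, which gives the first estimate. Apply it to $K/m$ for $1\leq m\leq R$ and use M\"obius inversion. As $d\geq3$, the errors $O_d((R/m)^{d-1})$ sum to $O_d(R^{d-1})$, and the omitted tail $\vol(K)\sum_{m>R}m^{-d}$ is $O_d(R)$.
\end{proof}

\section{Lattice polytopes with a large diameter}\label{sec.3}

The polytopes built in this section are shaped like a lens, and every path between the centers of the two sides of the lens will be long. Let $n=d-1$. On the open hypercube $(-1/2,1/2)^n$, consider the functions
$$
\phi(x)=\frac{1}{n}\sum_{i=1}^nf(x_i)\quad\text{and}\quad z(x)=F(\phi(x)),
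$$
where
$$
F(t)=\frac{1}{n}\int_0^t\left(1-e^{-2s}\right)^{n/2}ds.
$$
The function $z$ is strictly convex, its Hessian is positive definite away from the origin, and its gradient tends to infinity at the boundary of the hypercube. Its Legendre transform $g(b)=\max_x\,(b\cdot x-z(x))$ is therefore strictly convex on $\R^n$ and smooth away from the origin, and $\nabla g$ is the homeomorphism inverse to $\nabla z$. Denote $\Phi(b)=\phi(\nabla g(b))$. The sublevel sets of $\Phi$ are compact, $\Phi(0)=0$, and we will work in the shell
$$
\Omega=\left\{b\in\R^n:1/n\leq\Phi(b)\leq\log n\right\}.
$$

We first choose the region $U(b)$ from which edge vectors will be picked. Assertion (i) below will make these edges fit within the curvature of the lens, and assertion (ii) will force a path to use many of them.

\begin{lem}\label{lem.U}
There are a positive number $\kappa=\sqrt{2e/\pi}\,n+O(\log n)$ and a continuous family $(U(b))_{b\in\Omega}$ of $n$-dimensional convex bodies in $\R^n\setminus\{0\}$ such that, for all $b\in\Omega$ and $\xi\in\R^n$,
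\begin{itemize}
\item[(i)] $\displaystyle A(b):=\frac{1}{\zeta(d)}\int_{U(b)}uu^Tdu\prec\nabla^2g(b)$,
\item[(ii)] $\displaystyle\|\xi\|_b:=\frac{1}{\zeta(d)}\int_{U(b)}|u\cdot\xi|\,du\geq\kappa e^{-2\Phi(b)}\,|\nabla\Phi(b)\cdot\xi|$.
\end{itemize}
\end{lem}
\begin{proof}
Denote $x=\nabla g(b)$, $t=\phi(x)$, and $H=\nabla^2g(b)$. The derivatives of $\phi$ are taken at $x$ and those of $F$ at $t$. Note that $\nabla\Phi(b)=H\nabla\phi$ and
\begin{equation}\label{eq.Hinv}
H^{-1}=\nabla^2z(x)=\frac{F'}{n}\,\mathrm{diag}(f''(x_i))+F''\,\nabla\phi\nabla\phi^T.
\end{equation}
Let $\nu$ be the unit vector in the direction of $H^{1/2}\nabla\phi$. The cylinder
$$
K=\left\{y\in\R^n:1\leq y\cdot\nu\leq1+1/n,\ \|y-(y\cdot\nu)\nu\|\leq\sqrt{n+1}\right\}
$$
has volume $V=\omega_{n-1}(n+1)^{(n-1)/2}/n$. In a ball of dimension $n-1$ and radius $\sqrt{n+1}$, each coordinate has mean square $1$. Hence $\int_Kyy^Tdy\prec(1+1/n)^2VI$. It follows that (i) holds for
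$$
U(b)=\lambda H^{1/2}K,\quad\text{where}\quad\lambda^{n+2}(1+1/n)^2V\sqrt{\det H}=1.
$$

By (\ref{eq.Hinv}), $H^{-1}\succeq F''\nabla\phi\nabla\phi^T$, which implies $\|H^{1/2}\nabla\phi\|^2\leq1/F''$. As the centroid of $K$ is $(1+\frac{1}{2n})\nu$, we obtain
\begin{align*}
\int_{U(b)}|u\cdot\xi|\,du&\geq\lambda^{n+1}V\sqrt{\det H}\,\big|H^{1/2}\nu\cdot\xi\big|\\
&\geq\frac{V^\frac{1}{n+2}}{(1+1/n)^2}\sqrt{F''}\,(\det H)^\frac{1}{2n+4}\,|\nabla\Phi(b)\cdot\xi|.
\end{align*}
Now observe that $F''/F'=n/(e^{2t}-1)\leq n/(2t)$ and $(f')^2/f''=1-e^{-2f}\leq2f$. Since $f''=\pi^2e^{2f}$, equality (\ref{eq.Hinv}) yields
$$
\det H^{-1}=\left(\frac{\pi^2F'e^{2t}}{n}\right)^{n}\left(1+\frac{F''}{nF'}\sum_{i=1}^n\frac{f'(x_i)^2}{f''(x_i)}\right)\leq(n+1)\left(\frac{\pi^2F'e^{2t}}{n}\right)^{n}.
$$
Using $nF'\geq(1-e^{-2t})^{(n+2)/2}$, it follows that
$$
\sqrt{F''}\,(\det H)^\frac{1}{2n+4}\geq\frac{ne^{-t}}{\pi\sqrt{e^{2t}-1}}\left(\frac{\pi^2F'e^{2t}}{n\sqrt{n+1}}\right)^\frac{1}{n+2}\geq\frac{ne^{-2t}}{\pi\left(n^2\sqrt{n+1}\right)^\frac{1}{n+2}}.
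$$
This proves (ii) with
$$
\kappa=\frac{n}{\pi\zeta(d)(1+1/n)^2}\left(\frac{V}{n^2\sqrt{n+1}}\right)^\frac{1}{n+2},
$$
and the estimate of $\kappa$ follows from (\ref{eq.ball}).
\end{proof}

We now attach a small convex body to each point $a$ of $\Omega$. Given $\tau\in(0,1]$, denote
$$
B(a)=\{(u,t)\in U(a)\times\R:|u\cdot a-t|\leq\tau\}.
$$
As $U(a)$ is convex and avoids the origin, no two points of $B(a)$ are negative multiples of each other. Let $Y_a$ be the convex body in $\R^d$ with support function
$$
h_{Y_a}(w)=\frac{1}{2\zeta(d)}\int_{B(a)}|p\cdot w|\,dp.
$$
It lies within distance $O_d(\tau)$ of the origin. For $b\in\Omega$, the difference $\Theta(a,b)=h_{Y_a}(b,-1)-h_{Y_a}(a,-1)$ is equal to
$$
\frac{1}{2\zeta(d)}\int_{U(a)}\int_{-\tau}^\tau\big(|u\cdot(b-a)-t|-|t|\big)\,dt\,du,
$$
and the inner integral is at most $(u\cdot(b-a))^2$. Hence,
\begin{equation}\label{eq.Theta}
\Theta(a,b)\leq\tfrac{1}{2}(b-a)^TA(a)(b-a)\quad\text{and}\quad\Theta(a,b)=O_d(\tau).
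\end{equation}
Translate $Y_a$ by the vector
$$
q_a=\left(\nabla g(a),\ z(\nabla g(a))-\tfrac{1}{2}+h_{Y_a}(a,-1)\right).
$$
Since $g(a)=a\cdot\nabla g(a)-z(\nabla g(a))$, we get
\begin{equation}\label{eq.D}
h_{q_a+Y_a}(b,-1)=g(b)+\tfrac{1}{2}-D(a,b),
\end{equation}
where $D(a,b)=g(b)-g(a)-\nabla g(a)\cdot(b-a)-\Theta(a,b)$.

\begin{lem}\label{lem.tau}
If $\tau$ is small enough, then $D(a,b)>0$ for all distinct $a$ and $b$ in $\Omega$, and every body $q_a+Y_a$ is contained in $(-1/2,1/2)^n\times(-1/2,0)$.
\end{lem}
\begin{proof}
By Taylor's formula, Lemma \ref{lem.U}(i), the first part of (\ref{eq.Theta}), and the compactness of $\Omega$, there is a positive $r_0$ independent of $\tau$ such that $D(a,b)>0$ when $0<\|a-b\|\leq r_0$. When $\|a-b\|\geq r_0$, the quantity $g(b)-g(a)-\nabla g(a)\cdot(b-a)$ is bounded away from $0$ by strict convexity, while $\Theta(a,b)=O_d(\tau)$. This proves the first assertion. For the second one, note that $\nabla g(\Omega)$ is a compact subset of $(-1/2,1/2)^n$ on which $0<z\leq(\log n)/n<1/2$.
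\end{proof}

Fix such a $\tau$ and consider a small positive $r$. The function $D$ is continuous and vanishes on the diagonal. Let $\mu>0$ be its minimum over the pairs such that $\|a-b\|\geq r$. By compactness, there is a finite subset $\mathcal{A}$ of $\Omega$ such that every $b\in\Omega$ satisfies $D(a,b)\leq\mu/2$ for some $a\in\mathcal{A}$.

Denote $L=k^{1/(d+1)}$. For each $a\in\mathcal{A}$, let $Z_a$ be the Minkowski sum of the segments $[0,p]$, where $p$ ranges over $LB(a)\cap\PP^d$, translated by a lattice vector so that its center is within distance $\sqrt{d}$ of $kq_a$. By Lemma \ref{lem.count}, applied to the intersections of $LB(a)$ with half-spaces,
$$
\lim_{k\to\infty}\frac{1}{2k}\sum_{p\in LB(a)\cap\PP^d}|p\cdot w|=h_{Y_a}(w).
$$
In other words, $Z_a/k$ converges to $q_a+Y_a$. Let $P$ be the convex hull of the zonotopes $Z_a$ and of their mirror images with respect to the hyperplane $x_d=0$. By Lemma \ref{lem.tau}, when $k$ is large, $P$ is a $d$-dimensional lattice polytope contained in $(-k/2,k/2)^d$. Thus a lattice translate of $P$ is contained in $[0,k]^d$.

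\begin{lem}\label{lem.local}
If $k$ is large enough, then for every $b\in\Omega$, any vertex $v$ of $P$ such that $(b,-1)\in N(v)$ is a vertex of a zonotope $Z_a$ with $\|a-b\|<r$.
\end{lem}
\begin{proof}
When $k$ is large, the zonotopes $Z_a$ lie in the half-space $x_d<0$. A point in the mirror image of $Z_a$ then has a smaller scalar product with $(b,-1)$ than the corresponding point of $Z_a$. Hence $v$ is a vertex of some $Z_a$, and $a$ maximizes $h_{Z_a}(b,-1)$ over $\mathcal{A}$. The convergence of $h_{Z_a}(b,-1)/k$ to (\ref{eq.D}) is uniform over $\mathcal{A}\times\Omega$. Therefore $D(a,b)<\mu$ when $k$ is large, which implies $\|a-b\|<r$.
\end{proof}

\begin{thm}\label{thm.lower}
$\displaystyle\liminf_{k\to\infty}\frac{\delta(d,k)}{k^{d/(d+1)}}\geq\kappa\left(e^{-2/n}-\frac{1}{n^2}\right)$.
\end{thm}
\begin{proof}
Fix $\eta\in(0,1)$ and denote $\Gamma(b)=-\frac{\kappa}{2}e^{-2\Phi(b)}$. By Lemma \ref{lem.U}(ii), $|\nabla\Gamma(b)\cdot\xi|\leq\|\xi\|_b$. For $b\in\Omega$, let $U_r(b)$ be the intersection of the bodies $U(a)$ over all $a\in\Omega$ such that $\|a-b\|\leq2r$. For $b'\in\Omega$ such that $\|b'-b\|=r$, denote
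$$
S(b,b')=\{(u,t)\in U_r(b)\times\R:t\text{ is strictly between }u\cdot b\text{ and }u\cdot b'\}.
$$
As $r$ goes to $0$, the volume of $U(b)\setminus U_r(b)$ tends to $0$ uniformly in $b$. Hence, uniformly in $b$ and $b'$,
$$
\frac{\vol(S(b,b'))}{\zeta(d)}=\|b'-b\|_b+o(r)\quad\text{and}\quad|\Gamma(b')-\Gamma(b)|\leq\|b'-b\|_b+o(r).
$$
Moreover, $\|b'-b\|_b/r$ is bounded away from $0$. We can therefore fix $r$ so small that, for all such pairs,
$$
\frac{\vol(S(b,b'))}{\zeta(d)}\geq(1-\eta)|\Gamma(b')-\Gamma(b)|+r^2.
$$
We further require that $\Gamma$ varies by at most $\eta$ between points of $\Omega$ at distance at most $r$, and that $3r\|u\|\leq\tau$ for every $u$ in any of the bodies $U(a)$. By the last requirement,
\begin{equation}\label{eq.incl}
S(b,b')\subset B(a)\quad\text{whenever }a\in\Omega\text{ and }\|a-b\|\leq2r.
\end{equation}
Since $S(b,b')$ is the disjoint union of two convex sets, Lemma \ref{lem.count} shows that, for all large enough $k$ and all such pairs,
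\begin{equation}\label{eq.many}
\left|LS(b,b')\cap\PP^d\right|\geq(1-\eta)|\Gamma(b')-\Gamma(b)|L^d.
\end{equation}

Build $P$ with this value of $r$. Pick two vertices whose normal cones contain $(0,-1)$ and $(0,1)$, respectively, and let $v_0,\dots,v_m$ be any path from the first to the second. The normal cones of $P$ are pointed, so there is a continuous curve $w:[0,m+1]\to\R^d\setminus\{0\}$ from $(0,-1)$ to $(0,1)$ that sends each interval $[i,i+1]$ into $N(v_i)$. Before the first time $s^\star$ at which its last coordinate vanishes, $w(s)$ is a positive multiple of a vector $(b(s),-1)$. Here $b(0)=0$, and $b(s)$ goes to infinity as $s$ approaches $s^\star$. Hence there is a subinterval $[s',s'']$ of $(0,s^\star)$ along which $b(s)$ remains in $\Omega$ while $\Phi(b(s))$ goes from $1/n$ to $\log n$.

Let $s_0=s'$ and, as long as possible, let $s_{j+1}$ be the first time in $[s_j,s'']$ at which $b(s)$ is at distance $r$ from $b(s_j)$. This process stops after finitely many steps. Denote $b_j=b(s_j)$. We claim that
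\begin{equation}\label{eq.claim}
\lfloor s_{j+1}\rfloor-\lfloor s_j\rfloor\geq\left|LS(b_j,b_{j+1})\cap\PP^d\right|.
\end{equation}
Consider a point $p$ counted by the right-hand side, and an index $i$ such that $\lfloor s_j\rfloor\leq i\leq\lfloor s_{j+1}\rfloor$. The cone $N(v_i)$ contains $(b(s),-1)$ for some $s$ in $[s_j,s_{j+1}]$. By Lemma \ref{lem.local}, $v_i$ is a vertex of a zonotope $Z_a$ with $\|a-b_j\|\leq2r$. By (\ref{eq.incl}), $[0,p]$ is a generator of $Z_a$. Hence $v_i+p$ or $v_i-p$ belongs to $P$, and $N(v_i)$ lies on one side of $p^\perp$. However, $p^\perp$ strictly separates $(b_j,-1)$ from $(b_{j+1},-1)$. Two consecutive such cones thus lie on opposite sides of $p^\perp$, and the edge between the corresponding vertices is parallel to $p$. The points $p$ are pairwise non-collinear because they are primitive and belong to $LB(b_j)$. These edges are therefore distinct, which proves (\ref{eq.claim}).

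Summing (\ref{eq.claim}) over $j$ and using (\ref{eq.many}), the number of integers in $(0,s^\star)$ is at least
$$
(1-\eta)\left(\frac{\kappa}{2}\left(e^{-2/n}-\frac{1}{n^2}\right)-\eta\right)L^d.
$$
Reversing the path and using the symmetry of $P$, the same bound holds for the number of integers in $(s^\star,m+1)$. Hence $m$ is at least twice that bound. As $L^d=k^{d/(d+1)}$ and $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{The length of random shadow paths}\label{sec.4}

In this section and in the next one, $k\geq2$ and $P$ is a lattice polytope contained in $[0,k]^d$ with at least two vertices. We translate it into $[-k/2,k/2]^d$, which does not affect its edge vectors. Fix a vertex $v$ of $P$ and denote
$$
\eps=\tfrac{1}{2}d^{-1/6},\qquad\Lambda=\eps d,\qquad Y=[-\pi/\eps,\pi/\eps]^d.
$$

The inequalities $w\cdot(v-v')\geq1$, where $v'$ ranges over the other vertices of $P$, form a feasible system whose coefficients are integers of absolute value at most $k$. By Cramer's rule, this system has a solution whose coordinates are at most $d!\,k^d$ in absolute value. Normalizing it provides a unit vector $w_0$ such that
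\begin{equation}\label{eq.w0}
\|w-w_0\|\leq\frac{1}{d\,d!\,k^{d+1}}\quad\Longrightarrow\quad w\in N(v).
\end{equation}

Let $\gamma$ be a standard Gaussian vector in $\R^d$. For $\rho\in\R$ and $y\in\R^d$, denote
$$
w(\rho,y)=w_0+e^\rho(y+\eps\gamma)\quad\text{and}\quad G(\rho,y)=\frac{\E\,h_P(w(\rho,y))-h_P(w_0)}{ke^\rho}.
$$
The function $G$ is smooth, and convex in $y$. The symbol $\nabla$ will refer to the variable $y$. If $x$ is the vertex of $P$ that maximizes the scalar product with $w(\rho,y)$, then $k\nabla G=\E\,x$, and Gaussian integration by parts gives $\eps k\tr\nabla^2G=\E(x\cdot\gamma)$. Therefore,
\begin{equation}\label{eq.G}
\|\nabla G\|_\infty\leq\frac{1}{2},\qquad\tr\nabla^2G\leq\frac{d}{2\eps},\qquad\frac{v\cdot y}{k}\leq G\leq\frac{\|y\|_1+\eps d}{2}.
\end{equation}

We consider two kinds of random segments, where $y$ and $y'$ belong to $Y$. A \emph{radial segment of level $\rho$} is made of the points $w(t,y)$ for $\rho-\Lambda\leq t\leq\rho$. A \emph{transversal segment of level $\rho$} is made of the points $w(\rho,(1-t)y+ty')$ for $0\leq t\leq1$. Almost surely, such a segment avoids the normal cones of the faces of dimension at least $2$, and its extremities avoid the hyperplanes $u_E^\perp$. The vertices whose normal cones it meets then form a path in the graph of $P$, called its \emph{shadow path}. Let $\mathcal{U}$ be the set of the edge vectors along this path. These are pairwise non-collinear lattice vectors, because the segment meets each hyperplane $u_E^\perp$ at most once. In particular, the path has $|\mathcal{U}|$ edges.

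Call a symmetric positive definite matrix $W$ \emph{admissible} when $\det W=1$ and the ratio of any two of its eigenvalues is at most $80d^2$. Denote $\|u\|_W=\sqrt{u^TWu}$ and $\alpha=(144d^3\omega_{d-1})^{1/d}$. By (\ref{eq.ball}),
\begin{equation}\label{eq.alpha}
\alpha=\sqrt{\frac{2\pi e}{d}}\left(1+O\!\left(\frac{\log d}{d}\right)\right).
\end{equation}

\begin{lem}\label{lem.short}
Consider a radial or transversal segment of level $\rho$ and an admissible matrix $W$. If $\E\sum_{u\in\mathcal{U}}\|u\|_W\leq kS$, then
$$
\E|\mathcal{U}|\leq(\alpha S+1)\,e^\frac{\rho}{d+1}k^\frac{d}{d+1}+O_d\!\left((1+S)k^\frac{d-1}{d}\right).
$$
\end{lem}
\begin{proof}
Let $\ell>0$. The expected number of vectors $u$ in $\mathcal{U}$ such that $\|u\|_W>\ell$ is at most $kS/\ell$. Any other $u$ in $\mathcal{U}$ is orthogonal to a point of the segment, so that
$$
|u\cdot w_0|\leq e^\rho X\|u\|,\quad\text{where}\quad X=\pi\sqrt{d}/\eps+\|\gamma\|.
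$$
As $W$ is admissible, $W^{1/2}u$ then belongs to the intersection of the ball of radius $\ell$ centered at the origin with a slab of width $18d\,e^\rho X\ell$ orthogonal to $W^{-1/2}w_0$. This intersection has volume at most $18d\,e^\rho X\omega_{d-1}\ell^d$. Since $\det W=1$ and $\E X\leq8d$, Lemma \ref{lem.count} yields
$$
\E|\mathcal{U}|\leq\frac{kS}{\ell}+e^\rho(\alpha\ell)^d+O_d\!\left((1+\ell)^{d-1}\right).
$$
It remains to choose $\ell$ such that $\alpha\ell=\min\{(ke^{-\rho})^{1/(d+1)},k^{1/d}\}$.
\end{proof}

We now bound the sum that appears in Lemma \ref{lem.short}. Write the segment as $w(\rho(t),y(t))$, where $t$ ranges over an interval $T$ as in its definition. Its velocity is $e^{\rho(t)}\beta$, where $\beta=y+\eps\gamma$ in the radial case and $\beta=y'-y$ in the transversal one.

\begin{lem}\label{lem.CS}
For any symmetric positive definite matrix $W$,
$$
\left(\E\sum_{u\in\mathcal{U}}\|u\|_W\right)^2\leq k\left(\E\sum_{u\in\mathcal{U}}|u\cdot\beta|\right)\int_T\tr\!\left(W\nabla^2G(\rho(t),y(t))\right)dt.
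$$
\end{lem}
\begin{proof}
Let $p_t$ be the density of $w(\rho(t),y(t))$ and, for an edge $E$, denote
$$
m_E(t)=\frac{e^{\rho(t)}}{\|u_E\|}\int p_t\,d\sigma_E.
$$
By (\ref{eq.hess}), $k\nabla^2G(\rho(t),y(t))=\sum_Em_E(t)u_Eu_E^T$. The segment passes through a point $w$ of $N(E)$ at time $t$ exactly when
$$
\gamma=\frac{e^{-\rho(t)}(w-w_0)-y(t)}{\eps}.
$$
As a map of $(t,w)\in T\times N(E)$, the right-hand side has Jacobian
$$
\left(\eps e^{\rho(t)}\right)^{-d}e^{\rho(t)}\frac{|u_E\cdot\beta|}{\|u_E\|},
$$
and $p_t(w)$ is $(\eps e^{\rho(t)})^{-d}$ times the Gaussian density at $\gamma$. By this change of variables, the random variable equal to $1/|u_E\cdot\beta|$ when the shadow path uses $E$, and to $0$ otherwise, has expectation at most $\int_Tm_E(t)dt$. Multiplying by $\|u_E\|_W^2$ and summing over the edges gives
$$
\E\sum_{u\in\mathcal{U}}\frac{\|u\|_W^2}{|u\cdot\beta|}\leq k\int_T\tr\!\left(W\nabla^2G(\rho(t),y(t))\right)dt.
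$$
The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{cor}\label{cor.trans}
For a transversal segment of level $\rho$,
$$
\E|\mathcal{U}|\leq O\!\left(\sqrt{d}/\eps\right)e^\frac{\rho}{d+1}k^\frac{d}{d+1}+O_d\!\left(k^\frac{d-1}{d}\right).
$$
\end{cor}
\begin{proof}
The scalar product with $\beta$ increases along the shadow path, so that $\sum_{u\in\mathcal{U}}|u\cdot\beta|\leq k\|\beta\|_1\leq2\pi dk/\eps$. By Lemma \ref{lem.CS} and (\ref{eq.G}), we can use Lemma \ref{lem.short} with $W=I$ and $S=\sqrt{\pi}d/\eps$.
\end{proof}

The radial segments will account for the main term, and require more care. Almost surely, the half-line from $w_0$ in the direction $\beta=y+\eps\gamma$ meets the cones $N(E)$ one at a time, at points $w(\rho_E,y)$. The slope of $h_P$ along this half-line is initially $v\cdot\beta$, and increases by $|u_E\cdot\beta|$ at each such point. Thus,
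\begin{equation}\label{eq.ray}
kG(\rho,y)=v\cdot y+\E\sum_E|u_E\cdot\beta|\max\left\{0,1-e^{\rho_E-\rho}\right\},
\end{equation}
where the sum is over the edges whose normal cones are met. In particular, $G$ is non-decreasing in $\rho$. The moving average
$$
\bar{G}(\rho,y)=\frac{1}{(1+\eps)\Lambda}\int_{\rho-\Lambda}^{\rho+\eps\Lambda}G(t,y)\,dt
$$
is also non-decreasing in $\rho$ and convex in $y$, and it satisfies (\ref{eq.G}). Denote
$$
M=\nabla^2\bar{G}+\frac{\eps^3}{\pi^2}I\quad\text{and}\quad C(\rho)=\min_{y\in Y}\sqrt{\partial_\rho\bar{G}(\rho,y)\,\big(\det M(\rho,y)\big)^{1/d}}.
$$
The function $C$ is continuous and, by (\ref{eq.G}), $C(\rho)=O_d(1)$.

\begin{cor}\label{cor.rad}
If $y$ achieves the minimum that defines $C(\rho)$, then the radial segment of level $\rho$ corresponding to $y$ satisfies
$$
\E|\mathcal{U}|\leq\left((1+O(\eps))\sqrt{2\pi e}\,\Lambda\,C(\rho)+1\right)e^\frac{\rho}{d+1}k^\frac{d}{d+1}+O_d\!\left(k^\frac{d-1}{d}\right).
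$$
\end{cor}
\begin{proof}
In this proof, $M$ and $\bar{G}$ are evaluated at $(\rho,y)$. By (\ref{eq.ray}),
$$
\left(1-e^{-\eps\Lambda}\right)\E\sum_{u\in\mathcal{U}}|u\cdot\beta|\leq k\big(G(\rho+\eps\Lambda,y)-G(\rho-\Lambda,y)\big)=k(1+\eps)\Lambda\,\partial_\rho\bar{G}.
$$
By (\ref{eq.G}), the ratio of two eigenvalues of $M$ is at most $1+\pi^2d/(2\eps^4)\leq80d^2$. Hence $W=(\det M)^{1/d}M^{-1}$ is admissible. Moreover,
$$
\int_{\rho-\Lambda}^\rho\tr\!\left(W\nabla^2G(t,y)\right)dt\leq(1+\eps)\Lambda\tr(WM)=(1+\eps)\Lambda\,d\,(\det M)^{1/d}.
$$
By Lemma \ref{lem.CS}, we can therefore use Lemma \ref{lem.short} with
$$
S=\frac{(1+\eps)\Lambda\sqrt{d}\,C(\rho)}{\sqrt{1-e^{-\eps\Lambda}}}.
$$
As $\eps\Lambda=d^{2/3}/4$, the result follows from (\ref{eq.alpha}).
\end{proof}

\section{An upper bound on the diameter of lattice polytopes}\label{sec.5}

The following lemma is where the shape of the hypercube determines the constant. It is proven by comparing $\bar{G}$ with the Legendre transforms of the multiples of $f(x_1)+\dots+f(x_d)$.

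\begin{lem}\label{lem.max}
$\displaystyle\int_{-\infty}^{+\infty}C(\rho)^2d\rho\leq\frac{e^\eps}{(1-\eps)^3}\cdot\frac{d}{2\pi^2}$.
\end{lem}
\begin{proof}
For $s>0$ and $y\in\R$, denote $\psi_s(y)=\max_{|x|<1/2}\,(xy-sf(x))$. The maximum is achieved at the point $x$ such that $y=s\pi\tan(\pi x)$, and
\begin{equation}\label{eq.psi}
\psi_s'(y)=x,\qquad\psi_s''(y)=\frac{e^{-2f(x)}}{\pi^2s},\qquad\partial_s\psi_s(y)=-f(x).
\end{equation}
Consider a compact interval $[\rho_-,\rho_+]$ on which $C^2$ has a positive integral $Q$. Pick $Q'>Q$ and denote, for $\rho$ in this interval,
$$
s(\rho)=1-\frac{1}{Q'}\int_{\rho_-}^\rho C(t)^2dt
$$
and
$$
m(\rho)=\max_{y\in\R^d}\left((1-\eps)\bar{G}(\rho,y)-\sum_{i=1}^d\psi_{s(\rho)}(y_i)\right).
$$
This maximum exists by (\ref{eq.G}), since the slope of $\psi_s$ tends to $\pm1/2$ at $\pm\infty$.

Let $y$ be a point where it is achieved. Write $s$ for $s(\rho)$, and denote $x_i=\psi_s'(y_i)$ and $t=\frac{2}{d}\sum_if(x_i)$. By the first order condition and (\ref{eq.G}), $|x_i|\leq(1-\eps)/2$. Hence $\cos(\pi x_i)\geq\eps$, which shows that $y$ belongs to $Y$ and that the diagonal matrix $\Delta$ with entries $\psi_s''(y_i)$ satisfies $\Delta\succeq(\eps/\pi)^2I$. By the second order condition, $(1-\eps)\nabla^2\bar{G}\preceq\Delta$. Therefore,
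$$
M\preceq\frac{\Delta}{1-\eps}+\eps\Delta\preceq\frac{\Delta}{(1-\eps)^2}.
$$
According to (\ref{eq.psi}), $(\det\Delta)^{1/d}=e^{-t}/(\pi^2s)$. Since $C(\rho)^2=Q'|s'(\rho)|$, the definition of $C$ yields
$$
\partial_\rho\bar{G}(\rho,y)\geq(1-\eps)^2\pi^2Q'se^t|s'(\rho)|.
$$

The function $m$ is Lipschitz because it is the maximum over $Y$ of a continuously differentiable function of $(\rho,y)$. Wherever $m$ is differentiable, its derivative is the partial derivative of that function at any maximizer. Denote $\theta=2\pi^2(1-\eps)^3Q'/d$. By (\ref{eq.psi}), almost everywhere,
$$
m'=(1-\eps)\partial_\rho\bar{G}-\frac{d}{2}t|s'|\geq\frac{d}{2}\left(\theta se^t-t\right)|s'|\geq\frac{d}{2}\big(1+\log(\theta s)\big)|s'|,
$$
where the last inequality is $e^a\geq1+a$ with $a=t+\log(\theta s)$. Integrating, and writing $s_+=s(\rho_+)=1-Q/Q'$, we obtain
$$
m(\rho_+)-m(\rho_-)\geq\frac{d}{2}\int_{s_+}^1\big(1+\log(\theta s)\big)\,ds.
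$$

On the other hand, $m(\rho_-)\geq(1-\eps)\bar{G}(\rho_-,0)\geq0$. In addition, (\ref{eq.G}) and the inequality $\psi_s(y)\geq\frac{1-\eps}{2}|y|-sf(\frac{1-\eps}{2})$ give
$$
m(\rho_+)\leq\frac{\eps d}{2}+d\,s_+f\!\left(\frac{1-\eps}{2}\right).
$$
Now let $Q'$ decrease to $Q$, so that $s_+$ goes to $0$. As $\int_0^1(1+\log(\theta s))ds=\log\theta$, we get $\log(2\pi^2(1-\eps)^3Q/d)\leq\eps$, as desired.
\end{proof}

\begin{thm}\label{thm.upper}
For all $d\geq3$ and $k\geq2$,
$$
\delta(d,k)\leq\left(\sqrt{\frac{2e}{\pi}}\,d+O\!\left(d^{5/6}\right)\right)k^\frac{d}{d+1}+O_d\!\left(k^\frac{d-1}{d}\log k\right).
$$
\end{thm}
\begin{proof}
Let $v_\gamma$ be the vertex of $P$ that maximizes the scalar product with $\gamma$. We bound its expected distance to $v$. By the Cauchy--Schwarz inequality and Lemma \ref{lem.max},
$$
\int_{-\infty}^\Lambda C(\rho)e^\frac{\rho}{d+1}d\rho\leq e^\frac{\Lambda}{d+1}\left(\frac{d+1}{2}\int_{-\infty}^{+\infty}C(\rho)^2d\rho\right)^{1/2}\leq(1+O(\eps))\frac{d}{2\pi}.
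$$
By averaging, there is a $\rho_0$ in $[0,\Lambda]$ such that the levels $\rho_j=\rho_0-j\Lambda$ satisfy
\begin{equation}\label{eq.sum}
\Lambda\sum_{j\geq0}C(\rho_j)e^\frac{\rho_j}{d+1}\leq(1+O(\eps))\frac{d}{2\pi}.
\end{equation}
Note also that $\sum_{j\geq0}e^{\rho_j/(d+1)}=O(1/\eps)$.

For $j\geq0$, let $y_j$ achieve the minimum that defines $C(\rho_j)$. Further denote $y_{-1}=-e^{-\rho_0}w_0$, which also belongs to $Y$. Let $J$ be the least integer such that $e^{\rho_J}\leq k^{-2d-1}$, and note that $J=O_d(\log k)$. Starting from $w(\rho_J,y_{J-1})$, and for $j=J-1,\dots,0$ in this order, follow the radial segment from $w(\rho_{j+1},y_j)$ to $w(\rho_j,y_j)$ and then the transversal segment from there to $w(\rho_j,y_{j-1})$. This polygonal curve ends at $w(\rho_0,y_{-1})=\eps e^{\rho_0}\gamma$. The shadow paths of its segments therefore concatenate into a path that ends at $v_\gamma$.

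By (\ref{eq.w0}) and Markov's inequality, this path starts at $v$, except with probability $O_d(k^{-d})$. Since $P$ has at most $(k+1)^d$ vertices, the expected distance from $v$ to the first vertex of the path is $O_d(1)$. By Corollaries \ref{cor.trans} and \ref{cor.rad}, and by (\ref{eq.sum}), the expected distance from $v$ to $v_\gamma$ is thus at most
$$
\left((1+O(\eps))\sqrt{2\pi e}\,\frac{d}{2\pi}+O\!\left(\frac{\sqrt{d}}{\eps^2}\right)\right)k^\frac{d}{d+1}+O_d\!\left(k^\frac{d-1}{d}\log k\right).
$$
Both $\eps d$ and $\sqrt{d}/\eps^2$ are $O(d^{5/6})$. As $v_\gamma$ does not depend on $v$, the triangle inequality shows that the distance between any two vertices of $P$ is at most twice this quantity.
\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem \ref{thm.main}]
The lower bound follows from Theorem \ref{thm.lower} and from the estimate of $\kappa$ in Lemma \ref{lem.U}. Since $(d-1)/d<d/(d+1)$, the upper bound follows from Theorem \ref{thm.upper}.
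\end{proof}

\end{document}
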